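# NON-CONVERGENCE IN DEGENERATE TURÁN PROBLEMS

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a finite family $\mathcal F$ of graphs let $\operatorname{ex}(n,\mathcal F)$ be the largest number of edges in a graph on $n$ vertices with no subgraph from $\mathcal F$. Erdős and Simonovits conjectured that $\operatorname{ex}(n,\mathcal F)/n^\alpha$ tends to a positive limit for some $\alpha$. We show that this fails for a family of two bipartite graphs, and that for other finite families the upper and lower limits of $\operatorname{ex}(n,\mathcal F)/n^{3/2}$ are positive and have an arbitrarily large ratio.

## 1. Introduction

Extremal graph theory asks how many edges a graph on $n$ vertices can have if it contains no member of a given family $\mathcal F$. When no member is bipartite, the Erdős–Stone–Simonovits theorem says that $\operatorname{ex}(n,\mathcal F)/n^2$ has a positive limit. The remaining problems are called degenerate. Erdős and Simonovits conjectured that they behave just as regularly: for every finite $\mathcal F$ containing a bipartite graph, trivial cases aside, there should be a rational $\alpha$ and a constant $c>0$ such that

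$$\operatorname{ex}(n,\mathcal F)/n^{\alpha}\to c$$

(see [ES 70] and the survey of Füredi and Simonovits [FS 13, Section 1]).

This was verified for $C_4$ by Erdős, Rényi and Sós [ERS 66] and Brown [Br 66], for $\{C_4,C_5\}$ by Erdős and Simonovits [ES 82], and for $K_{2,t}$ by Füredi [Fü 96]. Bukh and Conlon [BC 18] proved that every rational number between 1 and 2 is the exponent of some finite family. For hypergraphs the analogous statement is false, by the theorem of Ruzsa and Szemerédi [RS 78]. For graphs, some of the best constructions work only in characteristic 2, for instance those of Lazebnik, Ustimenko and Woldar [LUW 99] for hexagons and of Verstraëte and Williford [VW 19] for theta graphs. However, they give only lower bounds, and we know of no earlier proof that the limit can fail to exist. In this paper we disprove the conjecture.

The plan has a parallel in the work of Łuczak and Shelah [ŁS 95], who studied random graphs in which the probability of an edge depends on the distance between its ends. They destroyed convergence by diluting the set of admissible distances. Once this set is lacunary, a fixed small configuration closes up for certain special $n$ and cannot do so for others (see their Theorem 6(ii)). We dilute the set of admissible orders of projective planes. The limit for $C_4$ exists because prime powers are dense, and by demanding that a fixed configuration close up we keep only the powers of 2. In [ŁS 95] the dilution is a part of the model. Here finitely many forbidden subgraphs must impose it on every competing graph, and most of our work goes into this.

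The paper is organized as follows. We begin with a few facts about planes and graphs without 4-cycles. In Section 3 we describe a bipartite graph $H$ on 15 vertices for which

$$0<\liminf_{n\to\infty}\frac{\operatorname{ex}(n,\{C_4,H\})}{n^{3/2}}<\limsup_{n\to\infty}\frac{\operatorname{ex}(n,\{C_4,H\})}{n^{3/2}}=\frac12 .$$

The argument is an approximate version of two classical results: Gleason's theorem [Gl 56] on planes in which all quadrangles have collinear diagonal points, and the theorem of Heinrich and Wallis [HW 81] on Latin squares with the most $2\times2$ subsquares. It applies only to nearly extremal graphs, so it yields only a small oscillation.

In Section 4 we treat graphs of any fixed positive density on the scale $n^{3/2}$. We show that if all subgraphs of bounded size can be drawn in planes over fields, then a positive part of the graph can be drawn in a plane over one finite field of order $O(\sqrt n)$. The proof adapts the sum-product arguments of Bourgain, Katz and Tao [BKT 04] and Tao [Ta 09] to a situation in which no ambient field is given. Gowers and Long [GL 20] studied a related passage from local to global structure for groups.

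In Section 5 we forbid all small bipartite graphs which cannot be drawn in any characteristic from a set $S$. It turns out that the limit exists if $S$ is infinite, and does not exist if $S$ is finite and the forbidden graphs are allowed to be large enough. For $S=\{p\}$ the normalized extremal number tends to $1/2$ along $n=p^{2k}$ and to $1/(2\sqrt p)$ along $n=p^{2k+1}$. We end with some remarks on what remains open.

## 2. Projective planes: tools and basic facts

A *configuration* is a finite bipartite graph whose two classes are called points and lines. Let $W$ be a set of its elements. A *chart* of $W$ over a field $K$ maps the points and the lines of $W$ injectively to points and lines of $PG(2,K)$, and preserves every incidence inside $W$. It need not preserve non-incidences. A bipartite graph is *representable in characteristic $p$* if it is a subgraph of the incidence graph of $PG(2,\overline{\mathbb F}_p)$.

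For a prime power $q$, the *polarity graph* $ER_q$ has the points of $PG(2,q)$ as vertices, and distinct $u,v$ are adjacent when $u\cdot v=0$. It has $q^2+q+1$ vertices, $q(q+1)^2/2$ edges and maximum degree $q+1$ ([ERS 66], [Br 66]).

**Fact 1.**

(i) *A configuration is representable in characteristic $p$ if and only if it has a chart over $\overline{\mathbb F}_p$. Disjoint unions of representable graphs are representable.*

(ii) *If $q$ is a power of $p$, every bipartite subgraph of $ER_q$ is representable in characteristic $p$.*

*Proof.* By duality we can exchange the two classes of any component. Since the field is infinite, projective transformations can move the components apart. This gives (i). For (ii), send each vertex $u$ of one class to the point $u$, and each vertex $v$ of the other class to the line $v^\perp$. ∎

**Fact 2.** *Let $G$ be a $C_4$-free graph on $n$ vertices with degrees $d_v$.*

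(i) *We have $\sum_v d_v(d_v-1)\le n(n-1)$, so $G$ has at most $(1/2+o(1))n^{3/2}$ edges.*

(ii) *One can delete at most $2n$ edges so that all degrees become at most $2\sqrt n$.*

*Proof.* Two vertices have at most one common neighbour, which gives (i). For the same reason any $j$ vertices have degree sum at most $n+\binom j2$. Hence fewer than $\lceil\sqrt n\rceil$ vertices have degree above $2\sqrt n$, and their degree sum is at most $2n$. ∎

We quote two more results. The first is the eigenvalue bound for incidences (see [Vi 11]). The second is the graph lemma behind the Balog–Szemerédi–Gowers theorem (see [TV 06, Section 6.4]).

**Fact 3.** *Any $s$ points and $t$ lines of $PG(2,Q)$ determine at most $st/Q+\sqrt{Qst}$ incidences.*

**Fact 4.** *For every $c>0$ there is $c'>0$ with the following property. If a bipartite graph has classes of size at most $M$ and at least $cM^2$ edges, then its classes have subsets $U$ and $V$, each of size at least $c'M$, such that every $u\in U$ and $v\in V$ are joined by at least $c'M^2$ walks of length three.*

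## 3. Two forbidden graphs

Let $H$ be the configuration with seven points $P_1,P_2,P_3,z_{00},z_{01},z_{10},z_{11}$ and the eight lines

$$\{P_1,P_2,P_3\},\quad \{P_1,z_{00},z_{01}\},\quad \{P_1,z_{10},z_{11}\},\quad \{P_2,z_{00},z_{10}\},$$
$$\{P_2,z_{01},z_{11}\},\quad \{P_3,z_{00},z_{11}\},\quad \{P_3,z_{01}\},\quad \{P_3,z_{10}\}.$$

It is the Fano plane with one line broken into two. As a graph it has 15 vertices and 22 edges.

**Theorem 1.**

(i) *If $q$ is a power of $2$, then $\operatorname{ex}(q^2+q+1,\{C_4,H\})\ge q(q+1)^2/2$.*

(ii) *If $\operatorname{ex}(n,\{C_4,H\})=(1/2-o(1))n^{3/2}$ along some sequence of values of $n$, then along this sequence $\sqrt n=(1+o(1))2^{k}$ for suitable integers $k=k(n)$.*

To prove (ii) we need to recover a group from permutations which almost commute. For partial maps $g,h$ of a set of size $m\to\infty$, write $g\approx h$ if they are defined and equal at all but $o(m)$ points. All estimates below are uniform in the maps involved.

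**Lemma 1.** *Let $X$ be a set of size $m\to\infty$, and let $(t_r)$ be a family of $(1+o(1))m$ permutations of $X$ such that*

(a) *$t_r^2\approx\mathrm{id}$ and $t_rt_s\approx t_st_r$ for all $r,s$;*

(b) *for all but $o(m)$ points $x$, the values $t_rx$ cover $(1-o(1))m$ points.*

*Then $m=(1+o(1))2^k$ for suitable integers $k$.*

*Proof.* Let $W_j$ be the set of products of at most $j$ of the $t_r$. Call a point $x$ *good* for $w\in W_4$ if it is as in (b) and $wt_rx=t_rwx$ for all but $o(m)$ indices $r$. By (a) and Markov's inequality, the error term can be chosen so that each $w\in W_4$ has $(1-o(1))m$ good points.

Suppose $x$ is good for both $w$ and $w'$, and $wx=w'x$. Then $wt_rx=w't_rx$ for all but $o(m)$ indices $r$, so $w\approx w'$. Thus two members of $W_4$ either agree at all but $o(m)$ points, or agree at no point which is good for both. In particular, agreeing at more than half of the points is an equivalence relation $\sim$ on $W_4$, and $w\sim w'$ implies $w\approx w'$.

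Choose a representative of each class. The sets $\{(x,wx):x\text{ is good for }w\}$ belonging to different representatives are disjoint, so there are at most $(1+o(1))m$ classes. On the other hand, by (b) there are $(1-o(1))m^2$ distinct pairs $(x,t_rx)$, and all but $o(m^2)$ of them lie on the graphs of the representatives of the $t_r$. So the $t_r$ occupy at least $(1-o(1))m$ classes.

For $w\in W_3$ the products $wt_r$ occupy as many classes as the $t_r$ do. Hence $wt_r\sim t_s$ for some $r,s$, and so $w\sim t_st_r$. Applying this twice, we see that every class meets $W_2$. We can therefore multiply classes by multiplying representatives from $W_2$. This operation is well defined and associative, and by (a) every class squares to the identity. The classes form an elementary abelian $2$-group of order $(1+o(1))m$. ∎

*Proof of Theorem 1.* By Fact 1, for (i) it is enough to show that $H$ has no chart in characteristic 2. In a chart no three of the points $z_{ij}$ are collinear, since among any three of them one is joined to the other two by distinct lines. So we may assume that $z_{ij}$ is the affine point $(i,j)$. Then $P_1$ and $P_2$ lie at infinity, and $P_3$ is the point at infinity of the line $y=x$. The last two lines of $H$ become $y=x+1$ and $y=x-1$, which coincide in characteristic 2. As $ER_q$ is also $C_4$-free, (i) follows.

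Now let $G$ be a $\{C_4,H\}$-free graph with $(1/2-o(1))n^{3/2}$ edges, and put $N=\sqrt n$. By Fact 2(i) we have $\sum_v(d_v-N)^2=o(n^2)$. Thus every degree is $o(n)$, all but $o(n)$ degrees are $(1+o(1))N$, and all but $o(n^2)$ pairs of vertices have a common neighbour. Call a vertex *typical* if it has degree $(1+o(1))N$ and has a common neighbour with all but $o(n)$ vertices. Almost all vertices are typical, so some vertex $\ell$ has three typical neighbours $P_1,P_2,P_3$.

Let $X_i$ be the set of neighbours of $P_i$ other than $\ell,P_1,P_2,P_3$. These three sets are disjoint and have size $(1+o(1))N$. Consider the vertices $z$ which are adjacent to none of $\ell,P_1,P_2,P_3$ but have a common neighbour with each $P_i$. There are $(1-o(1))N^2$ of them. Each has exactly one neighbour in each $X_i$, and two of them share at most one such neighbour. So they are the filled cells of a partial Latin square $L$ with rows $X_1$, columns $X_2$ and symbols $X_3$.

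Suppose that $r\ne s$, that $L(r,c)=L(s,c')$, and that the cells $(r,c')$ and $(s,c)$ are filled. Then

$$L(r,c')=L(s,c). \tag{1}$$

Indeed, otherwise $P_1,P_2,P_3$ and the four cells would be the points of a copy of $H$, whose lines are $\ell,r,s,c,c'$ and the three symbols.

Put $m=|X_2|$, and keep only the rows with $(1-o(1))m$ filled cells. There are $(1+o(1))m$ of them. For two such rows let $\tau_{rs}(c)=c'$ when $L(r,c)=L(s,c')$. This is an injection defined at all but $o(m)$ columns, and (1) gives $\tau_{rs}^2\approx\mathrm{id}$.

Fix one of these rows, called $0$, and extend each $\tau_{0r}$ to a permutation $t_r$ of $X_2$. Then $t_r^2\approx\mathrm{id}$ and $t_st_r\approx t_st_r^{-1}\approx\tau_{rs}$. Hence $(t_st_r)^2\approx\mathrm{id}$, and condition (a) of Lemma 1 follows. For a fixed column $c$ the values $\tau_{0r}(c)$ are distinct, and for almost all $c$ they are defined for almost all $r$. This gives (b). Lemma 1 now shows that $N=(1+o(1))2^k$. ∎

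**Corollary.** *The ratio $\operatorname{ex}(n,\{C_4,H\})/n^{3/2}$ has upper limit $1/2$ and a lower limit strictly between $0$ and $1/2$. Consequently $\operatorname{ex}(n,\{C_4,H\})/n^\alpha$ has a positive finite limit for no real $\alpha$.*

*Proof.* The upper limit is given by part (i) and Fact 2(i). The lower limit is positive by (i) and monotonicity in $n$. It is less than $1/2$ by (ii), applied to $n=2^{2k+1}$. ∎

## 4. Coordinates in dense configurations

The proof of Theorem 1 used the fact that almost every two vertices have a common neighbour. To obtain large oscillations we must deal with graphs in which only a small proportion of the pairs do.

**Theorem 2.** *There is an absolute constant $b_0$ such that for every $\varepsilon>0$ there are $\delta>0$ and $n_0$ with the following property. Let $n\ge n_0$, and consider a configuration with between $\varepsilon n$ and $n$ points and at most $n$ lines. Suppose that all degrees are at most $2\sqrt n$, that every point has degree at least $\varepsilon\sqrt n$, and that every set of at most $b_0$ elements has a chart. Then there are a finite field $F$ with $|F|\le\sqrt n/\delta$ and a set $P^*$ of at least $\delta n$ points such that*

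(i) *$P^*$, together with all lines containing at least two of its points, has a chart over $F$;*

(ii) *for every finite set $S$ of primes, if every set of at most $b_0\max S$ elements has a chart over a field with characteristic in $S$, then the characteristic of $F$ lies in $S$.*

We first set up the notation for the proof. Put $N=\sqrt n$. The symbols $\ll$ and $\gg$ hide positive constants depending only on $\varepsilon$, and $n$ is large in terms of $\varepsilon$. The word *bounded* always refers to an absolute constant, independent of $\varepsilon$. Since $b_0\ge4$, two points lie on at most one line.

The configuration has $\gg N^3$ incidences, so it has a subgraph with $\gg N^3$ edges and minimum degree $\gg N$. Hence there are $\gg N^5$ paths of length three from a line to a point. By convexity, there are $\gg N^6$ pairs of distinct such paths with the same ends. Averaging over the second vertices of the two paths, we find distinct points $O_1,O_2$ on a line $\ell$, and a set $P$ of $\gg N^2$ other points, each joined to both $O_1$ and $O_2$ by lines different from $\ell$.

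Apart from $\ell$, call a line *vertical* if it contains $O_1$, *horizontal* if it contains $O_2$, and *slanted* otherwise. There are at most $2N$ lines of each of the first two kinds. A point of $P$ lies on exactly one vertical and one horizontal line, is determined by them, and lies on at least $\varepsilon N-2$ slanted lines. After discarding at most half of $P$, we may assume that every horizontal line meeting $P$ contains $\gg N$ points of $P$. Let $B$ be the set of these horizontal lines. Thus

$$\text{any }\gg N\text{ members of }B\text{ together contain }\gg N^2\text{ points of }P. \tag{2}$$

A chart is *normal* if it sends $\ell$ to the line at infinity and $O_1,O_2$ to the vertical and horizontal directions. Every chart containing these three elements can be made normal by a projective transformation. In a normal chart each vertical line has an $x$-coordinate and each horizontal line has a $y$-coordinate. We use the same letter for the line and its coordinate.

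A *term* is a rational expression of bounded length in vertical and horizontal lines, in which one divides only by differences of two distinct lines of the same kind. It has a value in every normal chart containing the lines it mentions. For terms $u,v$ we write $u\equiv v$ if there is a bounded set $W$, called a *witness*, such that $u=v$ in every normal chart whose domain contains $W$.

The bounds on terms and witnesses grow from one step of the proof to the next, but there are only finitely many steps, and $b_0$ is chosen at the end. So any bounded number of relations $\equiv$ can be read in a single chart. We may therefore calculate with them as with equations in a field in which distinct lines of the same kind are distinct elements.

A family of terms is *small* if there is a set $\Sigma$ of $\ll N$ terms such that each member $u$ of the family satisfies $u\equiv s(u)$ for some $s(u)\in\Sigma$. We shall use the following test.

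$(*)$ *Let a term be attached to each element of a set $I$ of size $\ll N^{j+1}$. If each member of a family is $\equiv$ to the terms attached to $\gg N^j$ elements of $I$, then the family is small.*

To see this, take a maximal subfamily for which the corresponding subsets of $I$ are disjoint. It has $\ll N$ members, and every member of the family is $\equiv$ to one of them.

**Lemma 2.** *Let $B'\subseteq B$ and $|B'|\gg N$. There are distinct vertical lines $a_0,a_1$ and a set $A$ of $\gg N$ other vertical lines with the following property. For each $a\in A$, with $\lambda_a=(a-a_0)/(a_1-a_0)$, there are $\gg N^2$ pairs $(y,y')$ of distinct members of $B'$ such that*

$$y+\lambda_a(y'-y)\equiv y''\quad\text{for some }y''\in B'.$$

*Proof.* By (2), the lines of $B'$ contain $\gg N^2$ points of $P$. These points have $\gg N^3$ incidences with at most $N^2$ slanted lines. By convexity they form $\gg N^5$ ordered triples of distinct points on a common slanted line.

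The points of such a triple lie on distinct vertical lines $a_0,a_1,a$ and on distinct horizontal lines $y,y',y''$. The required relation holds, with the three points, the seven lines and $\ell,O_1,O_2$ as a witness. Given $a_0,a_1,a$, the triple is determined by $(y,y')$, so there are at most $4N^2$ triples for each choice of the vertical lines. Hence $\gg N^3$ of these choices have $\gg N^2$ triples each. It remains to fix the most frequent pair $(a_0,a_1)$. ∎

The next lemma is a form of the Balog–Szemerédi–Gowers theorem. Its second half follows an argument of Tao [Ta 08].

**Lemma 3.** *There is $B_1\subseteq B$ with $|B_1|\gg N$ such that the terms $y_1-y_2+y_3-y_4+y_5$, where $y_i\in B_1$, form a small family.*

*Proof.* Apply Lemma 2 to $B$ and fix one $\lambda=\lambda_a$. We obtain a bipartite graph on two copies of $B$ with $\gg N^2$ edges $(y,y')$, each labelled by an element $y''\in B$ with $y''\equiv(1-\lambda)y+\lambda y'$. Neither $\lambda$ nor $1-\lambda$ vanishes in any chart, so the label and one end of an edge determine the other end. Let $U,V$ be given by Fact 4.

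Fix $v,v'\in V$. Choose $u\in U$ and walks of length three from $u$ to $v$ and from $u$ to $v'$, with labels $z_1,z_2,z_3$ and $z_1',z_2',z_3'$. Since $z_1-z_2+z_3\equiv(1-\lambda)u+\lambda v$, and similarly for $v'$, we get

$$v-v'\equiv\lambda^{-1}(z_1-z_2+z_3-z_1'+z_2'-z_3').$$

There are $\gg N^5$ choices. They give distinct elements of $B^6$, because the walks can be retraced from $v$ and $v'$ using the labels. By $(*)$, the family $V-V$ is small. Write $v-v'\equiv s(v,v')\in\Sigma$.

Call a pair in $V^2$ *popular* if at least $|V|^2/(2|\Sigma|)\gg N$ pairs share its value of $s$. At least half of the pairs are popular. So there are $v_0\in V$ and $B_1\subseteq V$ with $|B_1|\ge|V|/2$ such that $(v,v_0)$ is popular for every $v\in B_1$.

Let $e_1,\dots,e_5$ be terms of the form $\pm(v-v_0)$ with $v\in B_1$. For each $i$ there are $\gg N$ pairs $(w_i,w_i')\in V^2$ with $e_i\equiv w_i-w_i'$. For every choice of these pairs,

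$$e_1+\dots+e_5\equiv s(v_0,w_1')+s(w_1,w_2')+\dots+s(w_4,w_5')+s(w_5,v_0).$$

The $\gg N^5$ choices give distinct elements of $\Sigma^6$. Indeed, the first summand determines $w_1'$, then $e_1$ determines $w_1$, then the second summand determines $w_2'$, and so on. By $(*)$, these sums form a small family. Each term in the statement is $v_0$ plus such a sum. ∎

**Lemma 4.** *There is $B_2\subseteq B$ with $|B_2|\gg N$ and the following property. Call a formal expression $(y_1-y_2)/(y_3-y_4)$, where $y_i\in B_2$ and $y_3\ne y_4$, a fraction. Then for any fractions $f,g$, each of the terms $f+g$, $f-g$ and $fg$ is $\equiv$ to $\gg N^3$ fractions.*

*Proof.* Let $D$ be the family of differences $y-y'$ with $y,y'\in B_1$. By Lemma 3, both $D$ and $D+D+B_1$ are small. For families of terms, write $\mathcal U\sqsubseteq\mathcal V$ if each member of $\mathcal U$ is $\equiv$ to a member of $\mathcal V$.

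We first note a version of Ruzsa's covering lemma. For every $B'\subseteq B_1$ with $|B'|\gg N$ there is a set $X$ of $\ll1$ terms such that

$$D\sqsubseteq D+D\sqsubseteq X+B'-B'. \tag{3}$$

Indeed, for $u\in D+D$ the set $\{s(u+y):y\in B'\}$ has $|B'|$ elements. Let $X\subseteq D+D$ be maximal such that these sets are disjoint. Then $|X|\ll1$, and for every $u$ we have $u+y\equiv x+y'$ for some $x\in X$ and $y,y'\in B'$.

Call a term $\theta$ a *multiplier* if $\theta D\sqsubseteq X+D$ for a set $X$ of $\ll1$ terms. By (3) with $B'=B_1$, the sum and the difference of two multipliers are multipliers. So is their product: if $\theta'd\equiv x'+d'$ and $\theta d'\equiv x+d''$, then $\theta\theta'd\equiv\theta x'+x+d''$.

Now apply Lemma 2 to $B_1$. For each $a\in A$ there are $y\in B_1$ and a set $B'\subseteq B_1$ of size $\gg N$ such that $y+\lambda_a(B'-y)\sqsubseteq B_1$. Then $\lambda_a(B'-B')\sqsubseteq D$, so $\lambda_a$ is a multiplier by (3). Consequently every polynomial of bounded length in the $\lambda_a$ is a multiplier.

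By averaging, one pair $(y_0,y_1)$ in Lemma 2 serves for $\gg N$ lines $a\in A$. For these lines write $y_0+\lambda_a(y_1-y_0)\equiv y_a\in B_1$. The $y_a$ are distinct, and we let $B_2$ be the set of them. Every fraction is $\equiv$ to a quotient of two differences of the $\lambda_a$. Hence each of $f+g$, $f-g$ and $fg$ is $\equiv$ to a quotient $\theta/\theta'$ of multipliers, where $\theta'$ vanishes in no chart.

Consider the terms $\theta(y-y_0)-\theta'(y'-y_0)$ for $(y,y')\in B_2^2$. By (3) they form a family $\sqsubseteq X+D$ with $|X|\ll 1$, so this family is small. By the Cauchy–Schwarz inequality there are $\gg N^3$ choices of distinct pairs $(y,y')$ and $(\tilde y,\tilde y')$ with the same value of $s$. For each of them

$$\theta(y-\tilde y)\equiv\theta'(y'-\tilde y').$$

Here $y\ne\tilde y$, since otherwise $y'=\tilde y'$ as well. Thus $\theta/\theta'\equiv(y'-\tilde y')/(y-\tilde y)$. ∎

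*Proof of Theorem 2.* For each two fractions $f,g$ use Lemma 4 to fix fractions

$$f\oplus g\equiv f+g,\qquad f\ominus g\equiv f-g,\qquad f\otimes g\equiv fg,$$

together with witnesses. Put $f\sim g$ if the two lines in the numerator of $f\ominus g$ are the same. This relation does not refer to any chart. Nevertheless, in every normal chart containing the witness for $f\ominus g$,

$$f=g\quad\text{if and only if}\quad f\sim g. \tag{4}$$

Consider a computation with fractions which uses $t$ operations $\oplus,\ominus,\otimes$ and comparisons $\sim$. Its witnesses have $O(t)$ elements altogether. By (4), in a normal chart containing them it is an ordinary computation in a field, with the same outcome of each comparison.

It follows that $\sim$ is an equivalence relation compatible with the operations, and that its classes form a commutative ring $F$, since each instance of these assertions is a computation of bounded length. Zero is the class of the fractions whose numerator has two equal entries, and every other fraction is inverted by exchanging its numerator and denominator. So $F$ is a field. By (4), $f\equiv g$ implies $f\sim g$. Hence Lemma 4, applied to $f+0$, shows that every class contains $\gg N^3$ of the $\ll N^4$ fractions. Therefore $|F|\ll N$.

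To prove (ii), compute $1,\ 1\oplus1,\dots$ up to $\max S$ summands, and compare each result with zero. If $b_0$ is large enough, this computation takes place in one chart over a field of some characteristic $p\in S$. Then $p=0$ in $F$.

It remains to prove (i). By (2), the lines of $B_2$ contain $\gg N^2$ points of $P$. After discarding at most half of these points we obtain a set $P'$ such that every vertical line meeting $P'$ contains $\gg N$ of its points. Some slanted line $m$ contains $\gg N$ points of $P'$. Let $P^*$ consist of the points of $P'$ on the vertical lines through these points. Then $|P^*|\gg N^2$.

For $z\in P^*$ let $z^*$ be the point of $P'$ which lies on $m$ and on the same vertical line as $z$. Let $y(z),y(z^*)\in B_2$ be the horizontal lines through $z$ and $z^*$. Fix distinct $y_2,y_3\in B_2$ and put

$$\Phi(z)=\left(\frac{y(z^*)-y_2}{y_3-y_2},\ \frac{y(z)-y_2}{y_3-y_2}\right)\in F^2 .$$

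Take a normal chart containing $m,y_2,y_3$ and boundedly many pairs $z,z^*$ with their vertical and horizontal lines. There $m$ has an equation $y=\alpha x+\beta$ with $\alpha\ne0$, because it differs from the vertical and the horizontal line through $z^*$. So the two fractions in $\Phi(z)$ are the coordinates of $z$ after an invertible affine transformation which does not depend on $z$.

By (4), $\Phi$ is injective. Moreover, three points have collinear images in $F^2$ if and only if they are collinear in such a chart which also contains the witnesses for the computation of their determinant. Including a line of the configuration in the chart, we see that $\Phi$ maps its points into a line of $F^2$.

Finally, suppose that two distinct lines, each containing two points of $P^*$, are mapped into the same line of $F^2$. Then the chosen points are all collinear in a chart containing both lines, so the two lines coincide in that chart. This is impossible, and (i) follows. ∎

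## 5. Families defined by the characteristic

For a non-empty set $S$ of primes and $b\ge4$, let $\mathcal F(S,b)$ be the family of bipartite graphs with at most $b$ vertices which are representable in no characteristic from $S$. This is a finite family containing $C_4$. Convergence for it depends only on whether $S$ is finite, provided $b$ is large.

**Theorem 3.**

(i) *If $S$ is infinite, then $\operatorname{ex}(n,\mathcal F(S,b))/n^{3/2}\to1/2$.*

(ii) *If $S$ is finite and $b\ge b_0\max S$, then*

$$\operatorname{ex}(n,\mathcal F(S,b))\le\frac n2\,\max_Q\min\Big\{Q,\frac nQ\Big\}+o(n^{3/2}), \tag{5}$$

*where $Q$ runs over the powers of the primes in $S$. The ratio $\operatorname{ex}(n,\mathcal F(S,b))/n^{3/2}$ has upper limit $1/2$ and a lower limit strictly between $0$ and $1/2$.*

*Proof.* The existence of a chart of a given configuration is a first order statement about the field. By the Lefschetz principle it either holds in $\overline{\mathbb F}_p$ for all large $p$ or fails for all large $p$. So if $S$ is infinite, no member of $\mathcal F(S,b)$ is representable in any large characteristic. By Fact 1, $ER_p$ is then $\mathcal F(S,b)$-free for all large primes $p$. Part (i) follows from the prime number theorem and Fact 2(i).

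For (5), fix $0<\eta<1/4$ and let $G$ be an $\mathcal F(S,b)$-free graph with average degree $d$. By Fact 2(ii) we may assume that all degrees are at most $2\sqrt n$. We may also assume that $d\ge\eta\sqrt n$. Then at least $\eta^2n/2$ vertices have degree at least $(1-\eta)d$.

Put each vertex into a set $R$ independently with probability $\eta$. By Markov's inequality, a given vertex has probability at least $\eta/2$ of lying in $R$ while at most a $2\eta$ fraction of its neighbours do. So we can choose $R$ to contain at least $\eta^3n/4$ vertices with at least $(1-3\eta)d$ neighbours outside $R$. Take these vertices as points, and the vertices outside $R$ as lines.

This configuration is a bipartite subgraph of $G$. Hence every set of at most $b$ of its elements has a chart over $\overline{\mathbb F}_p$ for some $p\in S$. Theorem 2, with $\varepsilon=\eta^3/4$, gives a set $P^*$ of at least $\delta n$ points and a field whose order $Q\le\sqrt n/\delta$ is a power of a prime in $S$.

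Let $I$ be the number of incidences between $P^*$ and the lines containing at least two of its points. Then $I\ge(1-3\eta)d|P^*|-n$. All these incidences are realized in $PG(2,Q)$, so by Fact 3

$$I\le(Q+1)|P^*|\qquad\text{and}\qquad I\le\frac{n|P^*|}{Q}+\sqrt{Qn|P^*|}.$$

Dividing by $|P^*|$, we obtain

$$(1-3\eta)d\le\min\{Q,n/Q\}+O_\eta(n^{1/4}).$$

Since $\eta$ is arbitrary, (5) follows.

Each interval $[2^j,2^{j+1})$ contains at most $|S|$ powers of primes in $S$. So it contains a real number $t$ which differs from every such power by a factor of at least $\rho=2^{1/(2|S|+2)}$. For $n=\lfloor t^2\rfloor$ the right-hand side of (5) is at most $(1/(2\rho)+o(1))n^{3/2}$. On the other hand, the graphs $ER_{p^k}$ for a fixed $p\in S$ show that the upper limit is $1/2$ and the lower limit is positive. ∎

For a single prime the bound (5) is attained on whole intervals.

**Theorem 4.** *Let $p$ be a prime and $b\ge b_0p$. Write $n=xq^2$, where $q$ is a power of $p$ and $1\le x<p^2$. Then, as $n\to\infty$,*

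$$\Big(\frac12-o(1)\Big)\max\Big\{\lfloor x\rfloor,\frac{x^2}{p}\Big\}q^3\ \le\ \operatorname{ex}(n,\mathcal F(\{p\},b))\ \le\ \Big(\frac12+o(1)\Big)\max\Big\{x,\frac{x^2}{p}\Big\}q^3 .$$

*In particular, the two bounds agree asymptotically whenever $x\ge p$ or $x$ is an integer.*

*Proof.* A power $Q$ of $p$ is either at most $q$ or at least $pq$. So the maximum in (5) is at most $\max\{q,n/(pq)\}$, which gives the upper bound.

For the lower bound we use two constructions. First, delete $q+1$ vertices from $ER_q$, take $\lfloor x\rfloor$ disjoint copies of the result, and add isolated vertices. This gives $(1/2-o(1))\lfloor x\rfloor q^3$ edges. Second, take the subgraph of $ER_{pq}$ induced by $n$ random vertices. Its expected number of edges is $(1/2+o(1))n^2/(pq)$, which equals $(1/2+o(1))x^2q^3/p$. By Fact 1, both graphs are $\mathcal F(\{p\},b)$-free. ∎

**Corollary.** *For every prime $p$ there is a finite family $\mathcal F$ of bipartite graphs with $\operatorname{ex}(n,\mathcal F)=\Theta(n^{3/2})$ such that*

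$$\frac{\operatorname{ex}(n,\mathcal F)}{n^{3/2}}\to\frac12\quad\text{along } n=p^{2k},\qquad\qquad \frac{\operatorname{ex}(n,\mathcal F)}{n^{3/2}}\to\frac1{2\sqrt p}\quad\text{along } n=p^{2k+1}.\qquad ∎$$

## 6. Final remarks and comments

Our examples do not rely on forbidding forests or disconnected graphs. Every forest is representable in every characteristic. By Fact 1, the family $\mathcal F(\{p\},b)$ may be replaced by its connected members.

The field in Theorem 2 does not depend on $S$. So for $\mathcal F=\mathcal F(\{2\},3b_0)\cup\mathcal F(\{3\},3b_0)$, an $\mathcal F$-free graph with at least $\eta n^{3/2}$ edges, for fixed $\eta>0$ and large $n$, would produce a field of characteristic both 2 and 3. Hence $\operatorname{ex}(n,\mathcal F)=o(n^{3/2})$, although each member of $\mathcal F$ has extremal number $\Omega(n^{3/2})$. This contradicts the compactness conjecture of [ES 82]. We claim no priority for this consequence. As we recall it, a counterexample to that conjecture, also playing characteristic 2 against characteristic 3, was announced by OpenAI in 2026.

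Two weaker forms of the Erdős–Simonovits conjecture are not settled here. The first concerns a single forbidden graph. We use $C_4$ to control common neighbourhoods, and we do not know how $\operatorname{ex}(n,H)$ behaves for the graph $H$ alone. The second asks only that $\operatorname{ex}(n,\mathcal F)=\Theta(n^\alpha)$ for some rational $\alpha$. All our oscillating families satisfy this with $\alpha=3/2$. The ratio of the upper and lower limits can be as large as we like, but we do not know whether it can be infinite.
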